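\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mt}{Main Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}

\title{Gaussian sums and counterexamples to the AJ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

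\begin{document}
\maketitle

\begin{abstract}
We show that the AJ conjecture is false. For every twisted Whitehead double of a nontrivial torus knot, and for many other satellites, each recurrence of the colored Jones polynomial acquires at $q=1$ the factor $L^2-(M^4-4M^2+1)L+M^4$, which does not divide the $A$-polynomial. The proof compares a Gaussian sum over colors with its stationary phase points and uses Rozansky's rational expansion of the colored Jones polynomial.
\end{abstract}

\section{Introduction}

The colored Jones polynomials $J_K(n)$ of a knot $K\subset S^3$ satisfy a linear recurrence whose coefficients are polynomials in $q$ and $q^n$. This theorem is due to S.~Garoufalidis and T.~L\^e \cite{GL}. If in the minimal recurrence we write $L$ for the shift of $n$ and $M^2$ for $q^n$, and then put $q=1$, we obtain a plane curve. Classical topology provides another curve in the same plane. It consists of the eigenvalues of the longitude and the meridian in $SL_2(\CC)$ representations of the knot group, and its equation is the $A$-polynomial \cite{CCGLS}.

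The AJ conjecture of Garoufalidis \cite{Ga} asserts that for every knot the two curves coincide, apart from lines $M=\mathrm{const}$. It was preceded by the skein-theoretic work of C.~Frohman, R.~Gelca and W.~LoFaro \cite{FGL}, and S.~Gukov arrived at a similar prediction from Chern--Simons theory \cite{Gu}. The conjecture has been proved for torus knots \cite{Hi,Tr}, for a class of two-bridge knots containing all twist knots \cite{Le}, for some pretzel knots \cite{LT} and for most cables of torus knots \cite{RZ}. R.~Detcherry and Garoufalidis established one inclusion for a version of the recurrence that depends on a diagram \cite{DG}. X.~Zhang found connected sums of torus knots for which the two polynomials differ by repeated factors \cite{Zha}, but the curves still agree in those examples. We know of no earlier example in which the curves differ, and the conjecture remains in use (see, e.g., \cite{HS}).

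We prove that the curves differ for all twisted Whitehead doubles of nontrivial torus knots, for instance for the untwisted double of the trefoil. The quantum curve has the extra component
\begin{equation}\label{B}
B(L,M):=L^2-(M^4-4M^2+1)\,L+M^4=0 .
\end{equation}

The method has points in common with L.~Rozansky's proof of the Lawrence conjecture \cite{Ro2}. There a gluing formula, which is a Gaussian sum over a color, is matched with the contribution of one stationary phase point by exact algebra, with no analytic estimates. The summand is controlled by the expansion of the colored Jones polynomial in powers of $q-1$ \cite{Ro1}. The only denominators of this expansion are powers of the Alexander polynomial, which is a $p$-adic unit at $p$-th roots of unity.

We also use this expansion and this property of the Alexander polynomial. The Whitehead double of a cable knot is described by a sum over the color $2j+1$ of the companion. Rozansky's expansion, examined at a root of unity, shows that the summand has a Gaussian part which cannot cancel against the rest. We then prove that every linear relation among these sums is inherited by the stationary phase points of the Gaussian part. This comparison is made modulo $q-1$, whereas that of \cite{Ro2} is a $p$-adic limit.

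The stationary point used in \cite{Ro2} is a fixed point of the Weyl symmetry and represents the trivial connection. The one that matters here is the other fixed point, $q^j=-1$. It gives the curve \eqref{B}, which represents no family of flat connections on the knot complement. This curve describes the deformations of the Whitehead link complement in which the second cusp stays parabolic. Its appearance agrees with a theorem of H.~Zheng \cite{Zhe}, by which the Kashaev invariants of doubles of certain torus knots grow at the rate given by the volume of the Whitehead link.

\section{Notation, background and results}

We use the variables $v$, $q=v^2$ and $h=q-1$, and the rings
\[
R=\QQ[v^{\pm1}]\subset\QQ[[h]],\qquad \FF=\QQ(v),
\]
where $v=(1+h)^{1/2}$. A bar denotes evaluation at $v=1$. We put
\[
\{m\}=v^m-v^{-m},\qquad \{m\}!=\{1\}\{2\}\cdots\{m\}.
\]
Three integer indices $n,k,j$ will occur. Their exponentials are denoted by
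\[
x=q^n,\qquad Q=q^k,\qquad y=q^j ,
\]
and the same letters serve as indeterminates.

For a knot $N$, let $J_N(n)\in\ZZ[q^{\pm1}]$ be the zero-framed Jones polynomial colored by the $n$-dimensional representation, equal to $1$ for the unknot. Let
\[
F_N(m)=\{m\}J_N(m),
\]
extended to an odd function of $m\in\ZZ$. The Alexander polynomial $\Delta_N$ is symmetric and satisfies $\Delta_N(1)=1$.

A \emph{recurrence} for $N$ is a polynomial $P(L,x)=\sum_{i=0}^d p_i(x)L^i$ with $p_i\in R[x^{\pm1}]$ such that
\[
\sum_{i=0}^d p_i(q^n)\,J_N(n+i)=0\qquad\text{for all large $n$.}
\]
Let $\hat A_N$ be a nonzero recurrence of least order with coprime coefficients in $\ZZ[q,x]$.

Consider the $SL_2(\CC)$ representations of the knot group which are upper triangular on the peripheral subgroup. Send each of them to the pair $(L,M)$ of upper left entries of the longitude and the meridian. The one-dimensional part of the Zariski closure of the image is the zero set of the $A$-polynomial $A_N(L,M)$. We state the AJ conjecture in the weak form that ignores multiplicities.

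\begin{conjecture}[S.~Garoufalidis \cite{Ga}]\label{AJ}
For every knot $N$, the polynomials $\hat A_N(L,M^2)|_{q=1}$ and $A_N(L,M)$ have the same irreducible factors, apart from monomials and factors independent of $L$.
\end{conjecture}

We recall three formulas for the colored Jones polynomial. Let
\[
\sigma_k(x)=\prod_{i=1}^k\,(x+x^{-1}-q^i-q^{-i}).
\]

\begin{theorem}[K.~Habiro \cite{Ha}]\label{habiro}
For every knot $N$ there are $a_k(N)\in\ZZ[q^{\pm1}]$ such that
\begin{equation}\label{cyc}
J_N(n)=\sum_{k\geq0}a_k(N)\,\sigma_k(q^n)\qquad(n\geq1).
\end{equation}
\end{theorem}

Since $\sigma_k(q^n)=0$ exactly when $k\geq n$, the coefficients of an expansion of this form are unique.

Let $W_t(C)$ be the Whitehead double of a knot $C$ with framing $t\in\ZZ$. One unit of framing multiplies the invariant of color $m$ by $q^{(m^2-1)/4}$. We choose the clasp so that the doubles $W_t(O)$ of the unknot are the twist knots of \cite{Ma}. Thus $W_1(O)$ is a trefoil and $W_{-1}(O)$ is the figure-eight knot. The other clasp produces the mirror images. Define
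\begin{equation}\label{psi}
c_k=v^{k(k+3)/2}\{k\}!,\qquad
\psi_k(j)=\frac{(-1)^j}{\{k+j+1\}!\,\{k-j\}!}\quad(0\leq j\leq k),
\end{equation}
and $\psi_k(j)=0$ for $j>k$.

\begin{theorem}[G.~Masbaum \cite{Ma}]\label{masbaum}
For all $t\in\ZZ$,
\[
a_k(W_t(O))=c_k\sum_{j\geq0}\psi_k(j)\,q^{tj(j+1)}\,\{2j+1\}.
\]
\end{theorem}

\begin{theorem}[H.~Morton \cite{Mo}; see also \cite{vdV}]
Let $r,s$ be coprime, and let $C$ be the $(r,s)$-cable of a knot $C'$, with $s\geq2$ strands. Then for $j\geq0$
\begin{equation}\label{cable}
F_C(2j+1)=q^{-rs\,j(j+1)}\sum_{i=-j}^{j}q^{ri(si+1)}\,F_{C'}(2si+1).
\end{equation}
\end{theorem}

We call a knot \emph{small} if its exterior contains no essential surface which is closed or has meridional boundary. The unknot and all two-bridge knots are small \cite{HT}.

\begin{mt}
Let $C$ be the $(r,s)$-cable of a knot $C'$, where $|r|\geq2$ and $s\geq2$. Let $K=W_t(C)$ for any $t\in\ZZ$, and let $B$ be the polynomial \eqref{B}.
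\begin{itemize}
\item[(1)] For every recurrence $P$ for $K$, the polynomial $\bar P(L,M^2)$ is divisible by $B(L,M)$.
\item[(2)] If $C'$ is a small knot or an iterated cable of a small knot, then $A_K(L,M)$ is not divisible by $B(L,M)$.
\end{itemize}
Hence Conjecture~\ref{AJ} fails for all the knots in (2). In particular, taking $C'$ to be the unknot, it fails for every twisted Whitehead double of every nontrivial torus knot.
\end{mt}

The discriminant of $B$ with respect to $L$ is $(M^2-1)^2(M^4-6M^2+1)$. It is not a square, so $B$ is irreducible over $\CC$.

\begin{remark}
The proof of (2) excludes all four curves $B(\pm L^{\pm1},M)=0$, so the conclusion does not depend on conventions for signs and orientations. All our examples are satellites. We do not decide the conjecture for hyperbolic knots, nor whether the curve $A_N=0$ is always contained in the quantum curve.
\end{remark}

\noindent\emph{Outline of the proof.}
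Proposition~\ref{double} writes $a_k(K)$ as $c_k\sum_j\psi_k(j)f(j)$, where $f$ is the framed invariant of $C$. Corollary~\ref{quot} isolates a Gaussian part of $f$. Proposition~\ref{phase} shows that a relation among such sums must vanish at the stationary phase point $y=-1$. Proposition~\ref{transfer} converts a recurrence for $K$ into relations of this kind, and (1) follows. For (2) we show that the curve $A_K=0$ meets the line $M=\sqrt{-1}$ inside $(\CC^*)^2$ only at $L=1$, whereas $B=0$ meets it at $L=3\pm2\sqrt2$.

\section{Preliminary results}

The main input from outside is the following expansion. Its leading term is the Melvin--Morton--Rozansky formula proved in \cite{BG}.

\begin{theorem}[L.~Rozansky \cite{Ro1}]\label{loop}
For every knot $N$ there are polynomials $\Pi_i\in\ZZ[x^{\pm1}]$, with $\Pi_0=1$, such that for all $n\geq1$
\[
J_N(n)=\sum_{i\geq0}\frac{\Pi_i(q^n)}{\Delta_N(q^n)^{2i+1}}\,h^i\qquad\text{in $\ZZ[[h]]$.}
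\]
\end{theorem}

\begin{lemma}\label{unique}
If $\Phi\in\QQ[[x-1,h]]$ vanishes at $x=q^n$ for infinitely many integers $n$, then $\Phi=0$.
\end{lemma}

\begin{proof}
Otherwise let $\Phi_d(x-1,h)$ be the nonzero homogeneous part of lowest degree $d$. Then $\Phi|_{x=q^n}=\Phi_d(n,1)\,h^d+O(h^{d+1})$, and $\Phi_d(n,1)$ is a nonzero polynomial in $n$.
\end{proof}

\begin{remark}
Some authors state the AJ conjecture for the sequence $\{n\}J_N(n)/\{1\}$ and allow $q^{1/4}$ and $M=q^{n/2}$ in the coefficients. The first change affects the polynomial at $q=1$ only by a factor depending on $M$. The second produces only linear combinations of our recurrences. Indeed, restricting to even $n$ and separating fractional powers of $q$, we get operators $P_0+MP_1$, with $P_0,P_1$ defined over $\QQ[q^{\pm1},x^{\pm1}]$, which annihilate $J_N$ at large even $n$. By Theorem~\ref{loop} and Lemma~\ref{unique} they do so at all $n\geq1$. Odd values of $n$ then show that $P_0$ and $P_1$ are recurrences.
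\end{remark}

Let $\cS$ be the space of germs at $+\infty$ of sequences $j\mapsto g(j)\in\FF$. It is a module over the algebra
\[
\cD=\FF\langle y^{\pm1},Y^{\pm1}\rangle/(Yy-qyY),\qquad
(yg)(j)=q^jg(j),\quad (Yg)(j)=g(j+1).
\]
For $c\in\FF^*$ and $m\in\ZZ$ define the \emph{Gaussian module}
\[
\cG(c,m)=\cD/\cD(Y-cy^m).
\]
It is the ring $\FF[y^{\pm1}]$ on which $Y$ acts by $w(y)\mapsto cy^mw(qy)$.

\begin{lemma}\label{simple}
The module $\cG(c,m)$ is simple. If $\cG(c,m)\cong\cG(c',m')$, then $m=m'$.
\end{lemma}

\begin{proof}
A nonzero submodule is an ideal $(w)$ such that $w(y)$ divides $w(qy)$. The finite set of nonzero roots of $w$ is stable under multiplication by $q$. So it is empty and $w$ is a unit. An isomorphism is multiplication by a unit $c''y^l$, and it commutes with $Y$ only if $cy^m=c'q^ly^{m'}$.
\end{proof}

From now on $C',C,r,s,t$ and $K$ are as in the Main Theorem. We put
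\begin{equation}\label{f}
e=t-rs,\qquad f(j)=q^{tj(j+1)}F_C(2j+1)\quad(j\geq0).
\end{equation}
Let $\cM_0\subset\cS$ be the $\FF[y^{\pm1}]$-span of the germs
\[
q^{tj(j+1)}F_{C'}(2sj+l),\qquad l\in\ZZ.
\]
It is stable under $Y^{\pm1}$, so it is a $\cD$-submodule. Let $\cM=\cD f+\cM_0$.

\begin{corollary}\label{quot}
The quotient $\cM/\cM_0$ is a free $\FF[y^{\pm1}]$-module with basis $f$, and
\begin{equation}\label{Yf}
Yf\equiv(qy)^{2e}f\pmod{\cM_0}.
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{cable}, the difference $f(j+1)-(qy)^{2e}f(j)$ equals
\[
q^{e(j+1)(j+2)+rs(j+1)^2}\Big((qy)^rF_{C'}(2sj+2s+1)-(qy)^{-r}F_{C'}(2sj+2s-1)\Big).
\]
Since $e+rs=t$, the prefactor is $q^{tj(j+1)}$ times a monomial in $q$ and $y$. This proves \eqref{Yf}. Thus $\cM/\cM_0$ is a quotient of $\cG(q^{2e},2e)$, and by Lemma~\ref{simple} it suffices to show that $f\notin\cM_0$.

Suppose that $f\in\cM_0$. After clearing denominators we have, for all large $j$,
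\begin{equation}\label{dep}
\eta\,F_C(2j+1)=\sum_l w_l(q^j)\,F_{C'}(2sj+l),
\end{equation}
where $0\neq\eta\in R$, $w_l\in R[y^{\pm1}]$ and the sum is finite. Apply Theorem~\ref{loop} to $C$ with $q^n=qy^2$, and to $C'$ with $q^n=q^ly^{2s}$. Each side of \eqref{dep} becomes the value at $y=q^j$ of a series in $h$ whose coefficients are rational functions of $y$ regular at $y=1$. By Lemma~\ref{unique} the two series are equal. All coefficients on the right lie in $\QQ[y^{\pm1},\Delta_{C'}(y^{2s})^{-1}]$. Taking the first nonzero coefficient on the left, we find that
\begin{equation}\label{pole}
\frac{y-y^{-1}}{\Delta_C(y^2)}\in\QQ\big[y^{\pm1},\Delta_{C'}(y^{2s})^{-1}\big].
\end{equation}

Up to a unit of $\ZZ[x^{\pm1}]$, the Alexander polynomial of the cable is
\[
\Delta_C(x)=\frac{(x^{rs}-1)(x-1)}{(x^r-1)(x^s-1)}\;\Delta_{C'}(x^s).
\]
Choose a prime $p$ dividing $r$ and a root of unity $\xi$ of order $ps$. Then $\xi^{rs}=1$, while $\xi^r\neq1$ and $\xi^s\neq1$. Hence $\Delta_C(\xi)=0$. On the other hand, $\zeta=\xi^s$ has order $p$, and $\Delta_{C'}(\zeta)\equiv1$ modulo the prime ideal $(1-\zeta)$ of $\ZZ[\zeta]$. Hence $\Delta_{C'}(\xi^s)\neq0$. So the function in \eqref{pole} has a pole at $y=\sqrt\xi$, where all elements of the ring on the right are regular. This is a contradiction.
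\end{proof}

Next we describe the relations among sums with the kernel $\psi_k(j)$. Put
\[
D_+=v\,(y+Y),\qquad D_-=v^{-1}+v\,yY .
\]
For $Q=q^k$ and any sequence $g$ we have
\[
\big((QD_+-D_-)g\big)(j)=v^{k+j}\{k+j+1\}\,g(j)+v^{k+j+1}\{k-j\}\,g(j+1).
\]
For $0\leq j\leq k$, the product of this expression with $\psi_k(j)$ is $T_j-T_{j+1}$, where
\[
T_j=\frac{(-1)^jv^{k+j}g(j)}{\{k+j\}!\,\{k-j\}!}\quad(0\leq j\leq k),\qquad T_{k+1}=0.
\]
Therefore, for all $k\geq0$,
\begin{equation}\label{tel}
\sum_{j\geq0}\psi_k(j)\,\big((q^kD_+-D_-)g\big)(j)=0\qquad\text{if $g(0)=0$.}
\end{equation}
This is a telescoping identity in the sense of \cite{WZ}. The following lemma says that there are no other relations.

\begin{lemma}\label{complete}
Let $f_0,\dots,f_d$ be sequences indexed by $j\geq0$ whose germs lie in $\cM$. Suppose that
\[
\sum_{i=0}^dq^{ik}\sum_{j\geq0}\psi_k(j)f_i(j)=0\qquad\text{for all $k\geq0$.}
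\]
Then there is $g\in\cM[Q]$ such that $\sum_iQ^if_i=(QD_+-D_-)g$ in $\cM[Q]$.
\end{lemma}

\begin{proof}
For any sequence $\varphi$, the equation $D_-g=\varphi$ has a solution with $g(0)=0$, found by recursion on $j$. Put $g_{-1}=0$, and define successively sequences $g_0,\dots,g_{d-1}$ vanishing at $j=0$ by
\begin{equation}\label{gi}
f_i=D_+g_{i-1}-D_-g_i .
\end{equation}
For $g=\sum_{i=0}^{d-1}Q^ig_i$ we obtain
\[
\sum_{i=0}^dQ^if_i-(QD_+-D_-)g=Q^d\,(f_d-D_+g_{d-1}).
\]
By the hypothesis and \eqref{tel}, $\sum_j\psi_k(j)(f_d-D_+g_{d-1})(j)=0$ for all $k\geq0$. The matrix $\psi_k(j)$ is triangular with nonzero diagonal, so $f_d=D_+g_{d-1}$. Thus \eqref{gi} holds also for $i=d$, with $g_d=0$.

It remains to show that the germs of the $g_i$ lie in $\cM$. Let $\gamma_i$ be their classes in $\cS/\cM$, and let $\cU$ be the $\cD$-module generated by these classes. By \eqref{gi},
\[
D_-\gamma_i=D_+\gamma_{i-1}\quad(0\leq i\leq d),\qquad\gamma_{-1}=\gamma_d=0 .
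\]
Adjoin the generators in the order $\gamma_0,\dots,\gamma_{d-1}$. This gives a finite filtration of $\cU$ in which each factor is a quotient of $\cD/\cD D_-=\cG(-q^{-1},-1)$. Adjoining them in the opposite order gives a filtration in which each factor is a quotient of $\cD/\cD D_+=\cG(-1,1)$. By Lemma~\ref{simple} these two modules are simple and not isomorphic. The Jordan--H\"older theorem forces $\cU=0$.
\end{proof}

Consider the Gaussian sum $\sum_j\psi_k(j)q^{ej(j+1)}$. At $v=1$ the ratio of two consecutive terms is $-y^{2e}(Q-y)/(Qy-1)$. The stationary phase points are those at which this ratio equals $1$, that is, the zeros of
\begin{equation}\label{S}
S(y,Q)=Qy-1+(Q-y)\,y^{2e}.
\end{equation}
This is a nonzero Laurent polynomial, and $S(-1,Q)=0$ for every $e$.

\begin{proposition}\label{phase}
Let $U\in R[y^{\pm1},Q^{\pm1}]$, and suppose that
\begin{equation}\label{rel}
\sum_{j\geq0}\psi_k(j)\,U(q^j,q^k)\,f(j)=0\qquad\text{for all large $k$.}
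\end{equation}
Then $\bar U(-1,Q)=0$.
\end{proposition}

\begin{proof}
Multiplication of $U$ by a power of $Q$, or by a factor $Q-q^i$, does not affect the conclusion. So we may assume that $U$ is a polynomial in $Q$ and that \eqref{rel} holds for all $k\geq0$. Lemma~\ref{complete} gives $Uf=(QD_+-D_-)g$ with $g\in\cM[Q]$. By Corollary~\ref{quot}, $g\equiv wf$ modulo $\cM_0[Q]$ for some $w\in\FF[y^{\pm1},Q]$, and
\begin{equation}\label{Uw}
U(y,Q)=(vQy-v^{-1})\,w(y,Q)+v\,(Q-y)\,(qy)^{2e}\,w(qy,Q).
\end{equation}
If $w=0$, there is nothing to prove. Otherwise write $w=(v-1)^mw_1$, where $m\in\ZZ$, the coefficients of $w_1$ are regular at $v=1$, and $\bar w_1\neq0$. Then \eqref{Uw} reads
\[
U=(v-1)^m\big(S\,\bar w_1+O(v-1)\big).
\]
Since $S\bar w_1\neq0$ and $U$ is regular at $v=1$, we have $m\geq0$. Hence $\bar U$ is divisible by $S$, and it vanishes at $y=-1$.
\end{proof}

\section{Proof of the Main Theorem}

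We begin with the formula for the double. Formulas of this type are known, see \cite{Ta,Zhe}.

\begin{proposition}\label{double}
With $f$ as in \eqref{f},
\begin{equation}\label{ak}
a_k(K)=c_k\sum_{j\geq0}\psi_k(j)\,f(j).
\end{equation}
\end{proposition}

\begin{proof}
Fix $n$. By the satellite formula \cite{MS} there are coefficients $\omega_m(n)$, independent of $N$ and $t$ and almost all zero, such that for every knot $N$
\[
J_{W_t(N)}(n)=\sum_{m\geq1}\omega_m(n)\,q^{t(m^2-1)/4}\,J_N(m).
\]
The functions $t\mapsto q^{t(m^2-1)/4}$ are linearly independent. So the $\omega_m(n)$ can be read off from the case $N=O$. By Theorem~\ref{masbaum} they vanish for even $m$, and
\[
\omega_{2j+1}(n)=\{2j+1\}\sum_kc_k\,\psi_k(j)\,\sigma_k(q^n).
\]
Now take $N=C$ and use the uniqueness of the coefficients in \eqref{cyc}.
\end{proof}

The next statement holds for every knot. The change of variables in it is the one studied by Garoufalidis and X.~Sun \cite{GS}.

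\begin{proposition}\label{transfer}
Let $P=\sum_{i=0}^dp_i(x)L^i$ be a recurrence for a knot $N$. There are an integer $m\geq 0$ and polynomials $w_{\nu,l}\in R[Q^{\pm1}]$, for $\nu=0,1$ and $0\leq l\leq m$, such that
\begin{equation}\label{arec}
\sum_{l=0}^mw_{\nu,l}(q^{k-l})\,a_{k-l}(N)=0\qquad\text{for $\nu=0,1$ and all large $k$,}
\end{equation}
and, with $E=x+x^{-1}-Q-Q^{-1}$,
\begin{equation}\label{symbol}
(1-x)^{d+1}E^d\,\bar P\Big(\frac{xQ-1}{x-Q},\,x\Big)=\sum_{\nu=0,1}x^\nu\sum_{l=0}^m\bar w_{\nu,l}(Q)\,E^l .
\end{equation}
\end{proposition}

\begin{proof}
Write $a_k=a_k(N)$ and $X=x+x^{-1}$. By Theorem~\ref{habiro} the series $\hat J(x)=\sum_ka_k\sigma_k(x)$ converges in $\QQ[[x-1,h]]$, and $\hat J(q^n)=J_N(n)$. Lemma~\ref{unique} gives (cf.\ \cite{GW})
\begin{equation}\label{PJ}
\sum_{i=0}^dp_i(x)\,\hat J(q^ix)=0 .
\end{equation}

We have $\{n\}\sigma_k(q^n)=\prod_{l=-k}^k\{n+l\}$. It follows that for $0\leq i\leq d\leq k$
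\[
(1-q^ix)\,\sigma_k(q^ix)=(1-x)\,\rho_i(x,q^k)\,\sigma_{k-d}(x),
\]
where $\rho_i\in R[x^{\pm1},Q^{\pm1}]$ is defined by
\[
\rho_i(q^n,q^k)=v^i\prod_{l=i}^{d-1}\{n-k+l\}\prod_{l=1-d}^{i}\{n+k+l\}.
\]
The two products have $d-i$ and $d+i$ factors. Since $\{n+k\}\{n-k\}=E$ and $\{n+k\}/\{n-k\}=(xQ-1)/(x-Q)$, we get
\[
\bar\rho_i=E^d\Big(\frac{xQ-1}{x-Q}\Big)^i .
\]
Define
\[
V(x,Q)=(1-x)\sum_{i=0}^dp_i(x)\,\rho_i(x,Q)\prod_{\substack{0\leq l\leq d\\ l\neq i}}(1-q^lx).
\]
Then $\bar V$ is the left side of \eqref{symbol}. Multiply \eqref{PJ} by $\prod_{l=0}^d(1-q^lx)$ and set aside the terms with $k<d$. This shows that
\begin{equation}\label{VJ}
\sum_{k\geq d}a_k\,V(x,q^k)\,\sigma_{k-d}(x)\in R[x^{\pm1}].
\end{equation}

The ring $R[x^{\pm1}]$ is free over $R[X]$ with basis $1,x$. Write accordingly $V=V_0+xV_1$, with $V_\nu\in R[Q^{\pm1}][X]$. If two series $\Phi_0,\Phi_1\in\QQ[[x-1,h]]$ are invariant under $x\mapsto x^{-1}$ and $\Phi_0+x\Phi_1=0$, then $(x-x^{-1})\Phi_1=0$, so both vanish. Therefore \eqref{VJ} implies
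\begin{equation}\label{Vnu}
\sum_{k\geq d}a_k\,V_\nu(X,q^k)\,\sigma_{k-d}(x)\in R[X]\qquad(\nu=0,1).
\end{equation}
Expand $V_\nu$ in a basis of monic polynomials in $X$:
\[
V_\nu(X,Q)=\sum_{l=0}^mw_{\nu,l}(Q)\prod_{i=1}^l\big(X-q^{i-d}Q-q^{d-i}Q^{-1}\big).
\]
At $v=1$ this gives \eqref{symbol}. It also gives $V_\nu(X,q^k)\sigma_{k-d}=\sum_lw_{\nu,l}(q^k)\sigma_{k-d+l}$. So for $k\geq d+m$ the coefficient of $\sigma_{k-d}$ in \eqref{Vnu} is the left side of \eqref{arec}. An element of $R[X]$ is a finite combination of the $\sigma_k$, and expansions in the $\sigma_k$ are unique. This proves \eqref{arec}.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
By \eqref{psi}, for $k\geq1$ and $j\geq0$,
\[
c_{k-1}\psi_{k-1}(j)=\frac{\{k+j+1\}\{k-j\}}{v^{k+1}\{k\}}\,c_k\psi_k(j)=\varepsilon(q^j,q^k)\,c_k\psi_k(j),
\]
where
\[
\varepsilon(y,Q)=\frac{vQ+(vQ)^{-1}-vy-(vy)^{-1}}{v\,(Q-1)} .
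\]
Let $P$ be a recurrence for $K$, and take the $w_{\nu,l}$ from Proposition~\ref{transfer}. Substitution of \eqref{ak} into \eqref{arec} gives the relation \eqref{rel} for each of the Laurent polynomials
\[
U_\nu(y,Q)=\prod_{i=0}^{m-1}(q^{-i}Q-1)\cdot\sum_{l=0}^mw_{\nu,l}(q^{-l}Q)\prod_{i=0}^{l-1}\varepsilon(y,q^{-i}Q).
\]
By Proposition~\ref{phase},
\[
\sum_{l=0}^m\bar w_{\nu,l}(Q)\,\bar\varepsilon(-1,Q)^l=0,\qquad
\bar\varepsilon(-1,Q)=\frac{(Q+1)^2}{Q(Q-1)} .
\]
Thus the right side of \eqref{symbol} vanishes when $E=\bar\varepsilon(-1,Q)$, that is, when
\begin{equation}\label{curve}
\frac{(x+1)^2}{x}=\frac{(Q+1)^2}{Q-1} .
\end{equation}

Let $(L,M)$ be a generic point of the irreducible curve $B=0$, and let $x=M^2$. None of $x$, $x\pm1$, $L\pm1$, $x+L$, $xL+1$ vanishes at this point. Put $Q=(xL+1)/(x+L)$. Then
\[
\frac{xQ-1}{x-Q}=L,\qquad Q\pm1=\frac{(x\pm1)(L\pm1)}{x+L}.
\]
Equation \eqref{curve} becomes
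\[
x(L+1)^2-(x-1)(L-1)(x+L)=0,
\]
and the left side is exactly $B(L,M)$. So \eqref{curve} holds. Moreover $x\neq1$ and $E=\bar\varepsilon(-1,Q)\neq0$. Now \eqref{symbol} gives $\bar P(L,M^2)=0$. Hence $B$ divides $\bar P(L,M^2)$.
\end{proof}

We turn to the $A$-polynomial. For doubles of torus knots it was studied by D.~Ruppe \cite{Ru}. We give a direct argument which covers all the companions in part (2).

Let $\KK$ be the function field of a smooth complex projective curve, let $\cO\subset\KK$ be the local ring of a point, and let $\fm$ be its maximal ideal. For a $2\times2$ matrix $g$ let $g^0=g-\frac12\tr g$ be its traceless part. The matrices commuting with a nonscalar $g$ are the linear combinations of $1$ and $g$. If $\mu\in SL_2(\KK)$ and $\tr\mu\in\cO$, then $\cO[\mu]=\cO+\cO\mu$ is a ring, and it contains the inverse of each of its elements of determinant $1$.

\begin{lemma}\label{integral}
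Let $N$ be a small knot or an iterated cable of a small knot. Let $\mu,\lambda$ be the images of its meridian and longitude under a representation of the knot group in $SL_2(\KK)$. If $\tr\mu\in\cO$, then $\lambda\in\cO[\mu]$.
\end{lemma}

\begin{proof}
First let $N$ be small. The knot group acts on the Bruhat--Tits tree of $SL_2(\KK)$, and the meridian fixes a vertex. If the whole group fixed no vertex, the Culler--Shalen construction would give a nonempty essential surface disjoint from a meridian \cite[\S1.3]{CGLS}. Such a surface is closed or has meridional boundary, which is excluded. So after conjugation the image lies in $SL_2(\cO)$.

The conjugates of the meridian generate the group. Hence if $\mu$ is scalar, or scalar modulo $\fm^l$, then the same is true of $\lambda$. If $\mu$ is scalar, we are done. Otherwise $\lambda^0=c\mu^0$ with $c\in\KK$, and $\mu^0\equiv0\pmod{\fm^l}$ implies $\lambda^0\equiv0\pmod{\fm^l}$. Thus $c\in\cO$, as required.

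Now let $N$ be an $(r',s')$-cable of a knot $N'$ for which the lemma holds. The exterior of $N$ is the union of a cable space and the exterior of $N'$. The regular fiber is central in the group of the cable space, and its image is $\mu^{\pm r's'}\lambda$. If this image is $\pm1$, then $\lambda\in\cO[\mu]$. Otherwise its centralizer is abelian, so the representation of the cable space factors through first homology. The peripheral matrices of $N'$ then satisfy $\mu'=\mu^{s'}$ and $\lambda=(\lambda')^{s'}$. Hence $\lambda\in\cO[\mu']\subset\cO[\mu]$.
\end{proof}

\begin{proposition}\label{line}
Under the assumption of part (2), if $L_0\in\CC^*$ and $A_K(L_0,\sqrt{-1})=0$, then $L_0=1$.
\end{proposition}

\begin{proof}
Suppose that $L_0\neq1$. A component of $A_K=0$ through $(L_0,\sqrt{-1})$ is dominated by an irreducible curve of representations. Choose a point above $(L_0,\sqrt{-1})$ on the smooth projective model of that curve. We obtain $\KK\supset\cO\supset\fm$ and a representation of the group of $K$ in $SL_2(\KK)$ whose peripheral eigenvalues $L,M$ are units of $\cO$ with
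\begin{equation}\label{cong}
x=M^2\equiv-1,\qquad L\not\equiv1\pmod\fm .
\end{equation}
These conditions are preserved by inverting $L$ or $M$, so orientations play no role.

The exterior of $K$ is the union of the exterior of $C$ and the exterior of the Whitehead link. Restrict the representation to the latter and use the notation of the Appendix, with $a,\ell_a$ belonging to $K$. Let $\mu,\lambda$ be the peripheral matrices of $C$. The gluing gives $\ell_b=\mu^{\pm1}$, and $b$ is the product of $\lambda^{\pm1}$ and a power of $\mu$.

By \eqref{cong}, $xL+1$ is a unit, so \eqref{A1} gives $\kappa\in\fm$. In particular $\kappa\neq2$, so $b$ is not scalar. By \eqref{A2}, $\tr\ell_b\in\cO$ and $\tr\ell_b\equiv-2$. Lemma~\ref{integral} applied to $C$ shows that $b\in\cO[\ell_b]$. Thus $\tau=\tr b\in\cO$, and
\[
b^0=c\,\ell_b^0\qquad\text{for some $c\in\cO$.}
\]
Taking determinants, we get $\tau^2-4=c^2\big((\tr\ell_b)^2-4\big)\equiv0$. Hence $\kappa^2-\tau^2(\kappa-1)\equiv4$ is a unit, and \eqref{A3} gives $\ell_b^0=-\alpha b^0$ with $\alpha\in\fm$. Then $(1+c\alpha)\,b^0=0$. This is impossible, because $1+c\alpha$ is a unit and $b$ is not scalar.
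\end{proof}

\begin{proof}[Proof of part (2) of the Main Theorem]
The polynomial $B(L,\sqrt{-1})=L^2-6L+1$ has the root $3+2\sqrt2$. By Proposition~\ref{line}, $A_K$ does not vanish at the corresponding point, so $B$ does not divide $A_K$. The same argument applies to the curves $B(\pm L^{\pm1},M)=0$.

By part (1), the irreducible polynomial $B$ divides $\hat A_K(L,M^2)|_{q=1}$. So Conjecture~\ref{AJ} fails for $K$.
\end{proof}

\appendix
\section{Appendix: representations of the Whitehead link group}

The Whitehead link is the two-bridge link of type $(8,3)$. In the standard two-bridge presentation, its group is generated by meridians $a,b$ of the two components. The words
\[
w_a=bab^{-1}a^{-1}b^{-1}ab,\qquad w_b=aba^{-1}b^{-1}a^{-1}ba
\]
commute with $a$ and $b$ respectively, and the longitudes are $\ell_a=w_aa^{-1}$ and $\ell_b=w_bb^{-1}$. We use the same letters for the images of these elements in $SL_2(\KK)$, and put
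\[
\kappa=\tr(aba^{-1}b^{-1}),\qquad\tau=\tr b .
\]

\begin{lemma}
Let $a=\mathrm{diag}(M,M^{-1})$ and $\ell_a=\mathrm{diag}(L,L^{-1})$, with $x=M^2\neq1$. Then
\begin{align}
\kappa\,(xL+1)&=(x+1)(L+1),\label{A1}\\
\tr\ell_b&=2+(\kappa-2)(\kappa-x-x^{-1}).\label{A2}
\end{align}
If $b$ is not scalar, then $\ell_b^0=-\alpha b^0$ for some $\alpha\in\KK$ satisfying
\begin{equation}\label{A3}
\alpha\,\big(\kappa^2-\tau^2(\kappa-1)\big)=\tau\kappa\,(2-\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Let $a'=bab^{-1}$ and $a''=b^{-1}ab$, so that $w_a=a'a^{-1}a''$. Both matrices have trace $M+M^{-1}$, and $\tr(a'a^{-1})=\tr(a''a^{-1})=\kappa$. Hence both have the diagonal entries
\[
d_1=\frac{x+1-\kappa}{M-M^{-1}},\qquad d_2=\frac{\kappa-1-x^{-1}}{M-M^{-1}} .
\]
The upper left entry of the equation $a'a^{-1}=w_a(a'')^{-1}$ is $d_1/M=LMd_2$. This is \eqref{A1}.

We have $\ell_b=a(a')^{-1}a^{-1}a'$. The formula for the trace of a commutator gives
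\[
\tr\ell_b=2(\tr a)^2+\kappa^2-(\tr a)^2\kappa-2,
\]
which is \eqref{A2}.

Finally, let $b'=aba^{-1}$ and $b''=a^{-1}ba$. Then $w_b(b'')^{-1}=b'b^{-1}$ and $\tr(b'b^{-1})=\tr\big(b(b'')^{-1}\big)=\kappa$. Since $w_b$ commutes with $b$, we can write $w_b=\alpha+\beta b$. Then $\ell_b=\beta+\alpha b^{-1}$, so $\ell_b^0=-\alpha b^0$. Take the trace of $w_b(b'')^{-1}=b'b^{-1}$, first as it stands and then after left multiplication by $b$. Using $b^2=\tau b-1$, we obtain
\[
\alpha\tau+\beta\kappa=\kappa,\qquad\alpha\kappa+\beta\tau(\kappa-1)=\tau .
\]
Multiplying the second equation by $\kappa$ and substituting $\beta\kappa$ from the first gives \eqref{A3}.
\end{proof}

\begin{remark}
Elimination of $\kappa$ from \eqref{A1} and \eqref{A2} gives
\[
\tr\ell_b+2=\frac{(x+1)^2\,L^2}{x\,(xL+1)^2}\;B(L^{-1},M).
\]
So, up to the orientation of the longitude, $B=0$ is the curve on which the longitude of the second component has trace $-2$. This is the description of the extra component given in the Introduction.
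\end{remark}

\end{document}
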